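# Essentially finite bundles determine the curve in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve of genus at least 2 over an algebraically closed field of characteristic $p>0$. We prove that Nori's fundamental group scheme determines $X$. More precisely, every tensor equivalence between the categories of essentially finite bundles on two such curves is induced by a unique isomorphism of the curves. Thus the isomorphism form of Grothendieck's anabelian conjecture holds for Nori's group, with no Galois action.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$. Curves are smooth, projective and connected over $k$. Tensor functors are $k$-linear and symmetric monoidal.

A vector bundle on a curve $X$ is *essentially finite* if it admits a reduction to a finite group scheme. These bundles form a Tannakian category $\mathrm{EF}(X)$. Its group is Nori's fundamental group scheme $\pi^N(X,x)$ [No], and the essentially finite $G$-torsors are those induced by homomorphisms $\pi^N(X,x)\to G$ [GR].

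### Previous results

How much of the geometry of $X$ do essentially finite bundles see? Ghiasabadi and Reppen [GR] studied this through density in moduli spaces. In characteristic 0 and genus at least 2, they proved non-density for groups of semisimple rank one. Weissmann [W] proved it for $\mathrm{GL}_n$ with $n\ge2$, and Olsson–Reppen–Tajakka [ORT] for all connected reductive groups other than tori. In characteristic $p$, essentially finite vector bundles are dense, by Ducrohet–Mehta [DM].

The strongest form of the question is whether these bundles determine the curve. For the étale fundamental group, which is a quotient of $\pi^N$, this is Tamagawa's weak Isom-conjecture; see [HYZ] for an account.

- Tamagawa [T1] proved its tame version for pointed curves of genus 0 over $\overline{\mathbb F}_p$.
- Following Raynaud [R3] and Pop–Saïdi [PS], Tamagawa [T2] proved that the tame fundamental group determines a hyperbolic curve over $\overline{\mathbb F}_p$ up to finitely many possibilities.
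- Otabe [Ot] proved that the maximal linearly reductive quotient of $\pi^N$ determines the genus, the number of punctures and the $p$-rank of a hyperbolic curve. He also proved that it varies in non-isotrivial families over $\overline{\mathbb F}_p[[t]]$.

To my knowledge, it was not known in any genus $g\geq2$ that $\pi^N$ determines the curve, even over $\overline{\mathbb F}_p$.

### New results

**Theorem A.** *Let $X$ and $X'$ be curves, with $X$ of genus $g\ge2$. For every tensor equivalence $\Phi:\mathrm{EF}(X)\to\mathrm{EF}(X')$ there is a unique $k$-isomorphism $h:X'\to X$ such that $\Phi\cong h^*$ as tensor functors.*

**Corollary B.** *For such curves, the natural map*
$$\mathrm{Isom}_k(X',X)\longrightarrow \mathrm{Isom}_k\big(\pi^N(X',x'),\pi^N(X,x)\big)\big/\text{conjugation by }\pi^N(X,x)(k)$$
*is bijective. In particular, $\mathrm{Out}_k\,\pi^N(X,x)=\mathrm{Aut}_k(X)$.*

Section 7 deduces reconstruction theorems over perfect fields and for all hyperbolic pointed curves.

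Both hypotheses are necessary. In characteristic 0, $\pi^N$ depends only on the genus. For an elliptic curve in characteristic $p$, it depends only on whether the curve is ordinary. Our proof uses the infinitesimal part of $\pi^N$, so it does not settle Tamagawa's conjecture for the étale group.

### Method

Let $B=F_*\mathcal O/\mathcal O$ be Raynaud's bundle. We show that $\mathrm{EF}(X)$ determines the sections of $B$, $B^\vee\otimes\omega$ and $\omega$ on every étale cover, together with the multiplication map between them (§4). Although $\chi(B)=0$, the bundle $B$ becomes globally generated on an étale cover, even after a small negative twist (§3).

We use these sections to transport rational functions with few poles from the covers of $X$ to those of $X'$. The argument is in the spirit of Kronecker's theorem on Hankel matrices of finite rank, and it recovers the curve (§5). The Cartier operator then recovers the functor (§6).

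## 2. Preliminaries

Let $X$ have genus $g\ge2$. Write $F$ for the absolute Frobenius, $\omega$ for the canonical bundle, and $C:F_*\omega\to\omega$ for the Cartier operator.

We use the following standard facts [No, BdS]. A bundle $E$ is essentially finite if and only if some $F^{n*}E$ becomes trivial on a finite étale cover. Such bundles are semistable of degree 0. The category $\mathrm{EF}(X)$ is closed under kernels, cokernels, tensor products, duals and $F^*$.

It is also closed under extensions. Indeed, on any curve $Y$, a class in $H^1(Y,\mathcal O)$ is the sum of a class killed by a power of Frobenius and a linear combination of Frobenius-fixed classes. The latter die on Artin–Schreier covers. Hence
$$H^0(X,E)=\mathrm{Hom}_{\mathrm{EF}(X)}(\mathcal O,E),\qquad H^1(X,E)=\mathrm{Ext}^1_{\mathrm{EF}(X)}(\mathcal O,E).\tag{1}$$

Put
$$B=F_*\mathcal O/\mathcal O,\qquad N_n=\ker(C^n:F^n_*\omega\to\omega),\qquad N=N_1 .$$
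These bundles commute with étale pull-back. Both $B$ and $N$ have rank $p-1$, and duality for $F$ gives a perfect pairing
$$\langle\ ,\ \rangle:B\otimes N\to\omega,\qquad \langle f,\eta\rangle=C(f\eta).$$
The differential gives an isomorphism $B\cong N$. We keep the two bundles separate, because we do not know in advance that a tensor equivalence respects this isomorphism.

We recall the canonical filtration of $F^*B$ [R1, Su]. Let $t$ be a local coordinate, and let $\partial$ be the action of $d/dt$ through the canonical connection. Locally $F^*F_*\mathcal O=\mathcal O[\tau]/(\tau^p)$, where $\tau=t\otimes1-1\otimes t$. So $F^*B$ has basis $\tau,\dots,\tau^{p-1}$, with
$$\partial\tau=0,\qquad \partial\tau^i=i\tau^{i-1}\quad(2\le i\le p-1).$$
The subbundles $\mathrm{Fil}^i$ spanned by $\tau^i,\dots,\tau^{p-1}$ are globally defined, and $\mathrm{Fil}^i/\mathrm{Fil}^{i+1}\cong\omega^i$.

**Lemma 2.1.** *For $E\in\mathrm{EF}(X)$ and $n\geq 1$, the bundle $N_n\otimes E$ is semistable of slope $g-1$.*

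*Proof.* For $n=1$ we follow the method of [Su]. We have $\chi(B\otimes E)=\chi(F^*E)-\chi(E)=0$, so the slope is $g-1$.

Let $S\subset B\otimes E$ be a subbundle. The induced filtration of $F^*S$ has graded pieces $S_i\subset\omega^i\otimes F^*E$, of ranks $r_i$. Since $F^*S$ is stable under $\partial$, we have $r_1\ge\dots\ge r_{p-1}$. Since $F^*E$ is semistable of degree 0,
$$p\deg S\le(2g-2)\sum_i i\,r_i\le(2g-2)\,\frac p2\sum_i r_i .$$
Thus $S$ has slope at most $g-1$.

In general, $N_n\otimes E$ is an iterated extension of the bundles $F^i_*(N\otimes F^{i*}E)$ for $0\le i<n$. The functor $F_*$ preserves $\chi$. It also preserves semistability in genus at least 2, by Mehta–Pauly [MP, Theorem 1.1]. ∎

**Lemma 2.2.** *Let $Z$ be an effective divisor with $p\deg Z<2g-2$. Every homomorphism $T:B(-Z)\to B$ is multiplication by a rational function.*

*Proof.* The line bundle $\mathrm{Fil}^{p-1}(-pZ)$ has larger degree than $\omega^i$ for all $i\le p-2$. So $F^*T$ sends $e=\tau^{p-1}$ to $ae$, for some rational function $a$.

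At the generic point, $F^*T$ commutes with $\partial$. Since $\partial^{p-1}e=0$, we get $\partial^{p-1}(ae)=0$. In the basis $e,\partial e,\dots,\partial^{p-2}e$, the last coefficient of $\partial^{p-1}(ae)$ is $(p-1)\partial a$. Hence $\partial a=0$, and $F^*T(\partial^je)=a\,\partial^je$ for all $j$. So $F^*T$ is scalar, and therefore so is $T$. ∎

## 3. Sections on the universal cover

Fix a universal étale cover $\widetilde X=\varprojlim Y$, where $Y$ runs through connected finite étale Galois covers of $X$. Let $K$ be its function field and $\Pi$ its Galois group.

Bundles, morphisms and divisors on $\widetilde X$ always mean objects pulled back from some $Y$. For a bundle $W$ put
$$\Gamma(W)=\varinjlim H^0(Y,W),\qquad \widetilde H^1(W)=\varinjlim H^1(Y,W).$$
Degrees on $\widetilde X$ are **normalized**: we divide the degree on $Y$ by $[Y:X]$. Thus there are line bundles of arbitrarily small positive degree. Lemma 2.2, applied to the curves $Y$, holds verbatim on $\widetilde X$.

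Call a bundle on $\widetilde X$ **positive** if it is an iterated extension of line bundles of positive degree. If $W$ is positive, there is an $\varepsilon>0$ such that $W\otimes L$ is positive for every line bundle $L$ of degree greater than $-\varepsilon$.

**Lemma 3.1.** *A semistable bundle of slope $g-1$ on $X$ is positive on $\widetilde X$. In particular $B$, $N$ and $N_n\otimes E$ are positive, for $E\in \mathrm{EF}(X)$.*

*Proof.* As in [Jo], pass to a cover $Y$ whose genus $g_Y$ exceeds the rank. The bundle stays semistable, so all its quotient bundles have $\chi\ge0$. By induction, it suffices to show that a bundle $W$ on $Y$ of rank $r<g_Y$ with $\chi(W)\ge0$ has a line subbundle of positive degree. This follows from the Mukai–Sakai bound [MS], whose proof we recall.

Let $a$ be the maximal degree on $Y$ of a line subbundle of $W$. Let $Q$ be the projective Quot scheme of rank-one subsheaves $A\subset W$ of degree $a$. They are all subbundles, and
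$$\dim Q\ge\chi\big(A^{-1}\otimes (W/A)\big)=\chi(W)-ra+g_Y-1.$$
The evaluation map $Q\to\mathbb P(W_y)$ at a point $y$ is finite. Indeed, its degree on a complete curve in $Q$ is independent of $y$. A curve contracted for one $y$ would therefore be contracted for all $y$, which is absurd. Hence $\dim Q\le r-1$, and $ra\ge g_Y-r>0$. ∎

The next lemma develops an idea of Raynaud [R2].

**Lemma 3.2.** *Let $L$ be a line bundle of positive degree on a cover $Y$. There are $s_1,s_2\in\Gamma(L)$ without common zero such that $s_ie=0$ in $\widetilde H^1(L)$ for all $e\in H^1(Y,\mathcal O)$.*

*Proof.* Raynaud proved that every curve of genus at least 2 has a connected étale cover of positive $p$-rank, and hence one of degree divisible by $p$ [R1, §4.3]. Enlarging $Y$, we may therefore assume that $p$ divides $[Y:X]$. Then its genus $m=[Y:X](g-1)+1$ is prime to $p$.

Let $j:Y\to J$ be an Abel–Jacobi map, let $\Theta$ be a theta line bundle, and let $d$ be the degree of $L$ on $Y$. We have $\deg j^*\Theta=m$, and $j^*$ is an isomorphism on $\mathrm{Pic}^0$ and on $H^1(\mathcal O)$. So $L^m\cong j^*M$, with $M$ algebraically equivalent to $\Theta^d$.

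The bundle $[m]^*M$ is algebraically equivalent to $\Theta^{m^2d}$. Since $\mathrm{Pic}^0(J)$ is divisible, $[m]^*M\cong H^m$ for some $H$ algebraically equivalent to $\Theta^{md}$. As $md\ge2$, the bundle $H$ is globally generated and $H^1(J,H)=0$.

The map $[m]$ is étale. So on some cover $Y_1$ of $Y$, the map $j$ lifts to $j_1:Y_1\to J$ with $[m]\circ j_1=j$. There $L$ and $j_1^*H$ differ by an $m$-torsion line bundle. Since $p\nmid m$, we may enlarge $Y_1$ so that $L\cong j_1^*H$.

Take for $s_1,s_2$ the pull-backs of two general sections of $H$. On $Y_1$, every $e\in H^1(Y,\mathcal O)$ lies in $j_1^*H^1(J,\mathcal O)$. Hence $s_ie\in j_1^*H^1(J,H)=0$. ∎

**Proposition 3.3.** *Let $W$ be positive.*

(a) *For every $\delta>0$ there is a surjection $\mathcal O^m\to W$ on $\widetilde X$ whose kernel is an iterated extension of line bundles of degree greater than $-\delta$. In particular, $W$ is globally generated on $\widetilde X$.*

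(b) *Given finitely many classes in $\widetilde H^1(W)$ and a line bundle $L$ of positive degree, there are $s_1,s_2\in\Gamma(L)$ without common zero which kill all these classes in $\widetilde H^1(W\otimes L)$.*

*Proof.* For a given $W$, (a) implies (b) by Lemma 3.2, because $\widetilde H^1(\mathcal O^m)\to \widetilde H^1(W)$ is onto. We prove (a) by induction on the rank. Fix $\delta$, and call a generating family of sections *good* if its kernel is as in (a).

Suppose that $t_1,\dots,t_m$ is good for a bundle $U$, with kernel $R$. Suppose also that $s_1,s_2$ generate a line bundle $L$ with $0<\deg L<\delta$. Then the family $(s_it_j)$ is good for $U\otimes L$. Indeed, the kernel of
$$\mathcal O^{2m}\to L^{\oplus m}\to U\otimes L$$
is an extension of $R\otimes L$ by $(L^{-1})^{\oplus m}$.

Every line bundle of positive degree is a tensor product of line bundles with degrees in $(0,\delta)$. Starting from $U=\mathcal O$ and using Lemma 3.2, we obtain (a) in rank one.

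In general, write $0\to W_1\to W\to A\to0$, with $W_1$ positive and $A$ a line bundle of positive degree. Choose $L$ with $0<\deg L<\delta$ such that $W_1\otimes L^{-1}$ and $A\otimes L^{-1}$ are positive. Let $(t_j)$ be good for $A\otimes L^{-1}$.

The obstructions to lifting the $t_j$ lie in $\widetilde H^1(W_1\otimes L^{-1})$. By induction, they are killed by sections $s_1,s_2$ generating $L$. So the good family $(s_it_j)$ for $A$ lifts to $W$. These lifts, together with a good family for $W_1$, form a good family for $W$. ∎

If $\deg L>0$, then $\Gamma(L)$ is infinite-dimensional. To see this, write $L=L_0^n\otimes L_1$ with $L_0,L_1$ of positive degree. Then $L_0$ has two independent sections and $L_1$ has a nonzero one, so $\dim\Gamma(L)>n$.

We need three further consequences.

**Lemma 3.4.** *Let $W$ be positive, let $S\subset\Gamma(W)$ be a subspace of finite codimension, and let $\delta>0$. Then finitely many elements of $S$ generate a subsheaf $W(-Z)$, with $Z$ effective and $\deg Z<\delta$.*

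*Proof.* Choose $L$ with $0<\deg L<\delta$ and $W\otimes L^{-1}$ positive. Let $w_1,\dots,w_m$ generate $W\otimes L^{-1}$. Since $\Gamma(L)$ is infinite-dimensional, some nonzero $s\in\Gamma(L)$ satisfies $sw_j\in S$ for all $j$. Take $Z=\mathrm{div}(s)$. ∎

**Lemma 3.5.** *For every $\delta>0$, the field $K$ is generated by the functions whose polar divisor has degree less than $\delta$.*

*Proof.* Let $f\in K$ be nonconstant. Choose $Y$ on which $f$ is defined, with $2/[Y:X]<\delta$. Write $\mathrm{div} f=\sum_{i=1}^n(P_i-Q_i)$ with $P_i,Q_i\in Y(k)$. Put $D_j=\sum_{i\le j}(P_i-Q_i)$, and fix $R\in Y(k)$.

Choose nonzero functions $f_j\in\Gamma(\mathcal O(R-D_j))$, with $f_0=1$ and $f_n=f$. They exist because $\deg(R-D_j)>0$. Then $\mathrm{div} f_j=D_j-R+R_j$, with $R_j$ effective of degree $1/[Y:X]$. The polar divisor of $f_j/f_{j-1}$ is at most $Q_j+R_{j-1}$, and $f=\prod_j f_j/f_{j-1}$. ∎

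Let $\mathcal P\subset\Gamma(\omega)$ be the $k$-span of the products $\langle v,w\rangle$, for $v\in\Gamma(B)$ and $w\in\Gamma(N)$.

**Lemma 3.6.** *Fix $q\ge1$, and let $L$ be a line bundle of sufficiently small positive degree. For any finitely many $\xi_j\in\Gamma(\omega\otimes L^{-q})$, there is a nonzero $s\in\Gamma(L)$ with $s^q\xi_j\in\mathcal P$ for all $j$.*

*Proof.* By Proposition 3.3(a), there is a surjection $\mathcal O^m\to B$ with kernel $R$ such that $R\otimes N$ is positive. Take $\deg L$ small enough that $R\otimes N\otimes L^{-q}$ is positive. Consider
$$0\to R\otimes N\to N^{\oplus m}\to B\otimes N\to0 .$$
The pairing $B\otimes N\cong\mathcal End(B)\otimes\omega\to\omega$ is the trace. It splits, because the rank $p-1$ is invertible in $k$. So $\xi_j$ lifts to some $\widetilde\xi_j\in\Gamma(B\otimes N\otimes L^{-q})$.

By Proposition 3.3(b), some nonzero $s\in\Gamma(L)$ kills the boundaries of all the $\widetilde\xi_j$ in $\widetilde H^1(R\otimes N\otimes L^{-q})$. Then $s^q\widetilde\xi_j$ lifts to $\Gamma(N)^{\oplus m}$. Hence $s^q\xi_j\in\mathcal P$. ∎

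## 4. What a tensor equivalence preserves

Let $\Phi:\mathrm{EF}(X)\to\mathrm{EF}(X')$ be a tensor equivalence. Primes denote objects attached to $X'$. By (1), $\Phi$ induces natural isomorphisms $H^i(X,E)\cong H^i(X',\Phi E)$. In particular, $X'$ has genus $g$.

**Frobenius.** The map $F^*e\mapsto e^p$ identifies $F^*E$ with the image of $(E^{\otimes p})^{S_p}\to\mathrm{Sym}^pE$. This description uses only kernels, cokernels and the symmetric tensor structure, and it is compatible with tensor products. It gives an isomorphism $\Phi F^*\cong F^*\Phi$, compatible with tensor products, which we treat as an identification. Consequently $\Phi$ respects the maps $F^*:H^i(X,E)\to H^i(X,F^*E)$.

**Covers.** For a finite étale $X$-scheme $Y$, let $A_Y$ be the direct image of $\mathcal O_Y$. These are exactly the commutative algebra objects of $\mathrm{EF}(X)$ with nondegenerate trace form. So $\Phi$ gives an equivalence $Y\mapsto Y'$ between the categories of finite étale covers, with $A_{Y'}=\Phi(A_Y)$.

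We obtain a universal cover $\widetilde X'=\varprojlim Y'$ with the same Galois group $\Pi$. Let $K'$ be its function field. The canonical isomorphism $F^*A_Y\cong A_Y$ is the restriction of the multiplication $\mathrm{Sym}^pA_Y\to A_Y$, so $\Phi$ respects it.

**Differential forms.** Serre duality identifies $H^0(X,\omega\otimes E)$ with $H^1(X,E^\vee)^\vee$. It therefore gives isomorphisms, natural in $E$,
$$\gamma_E:H^0(X,\omega\otimes E)\xrightarrow{\ \sim\ }H^0(X',\omega'\otimes\Phi E).$$
The Cartier operator induces a map
$$C_E:H^0(X,\omega\otimes F^*E)=H^0(X,F_*\omega\otimes E)\to H^0(X,\omega\otimes E).$$
In terms of Serre duality, it is characterized by $(C_E\eta,e)^p=(\eta,F^*e)$ for all $e\in H^1(X,E^\vee)$. Hence
$$\gamma_E\circ C_E=C_{\Phi E}\circ\gamma_{F^*E}.\tag{2}$$
Applying this to $E\otimes A_Y$ and passing to the limit, we get isomorphisms $\gamma_E:\Gamma(\omega\otimes E)\to\Gamma(\omega'\otimes\Phi E)$ which still satisfy (2). Write $\gamma=\gamma_{\mathcal O}:\Gamma(\omega)\to\Gamma(\omega')$.

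**Proposition 4.1.** *There are $\Pi$-equivariant $k$-linear isomorphisms $\alpha:\Gamma(B)\to\Gamma(B')$ and $\beta:\Gamma(N)\to\Gamma(N')$ such that*
$$\gamma\langle v,w\rangle=\langle\alpha v,\beta w\rangle\qquad\text{for all }v\in\Gamma(B),\ w\in\Gamma(N).\tag{3}$$

*Proof.* Put $A=A_Y$. Frobenius is bijective on $H^0(Y,\mathcal O)=k$. Therefore
$$H^0(Y,B)=\ker\big(F^*:H^1(X,A)\to H^1(X,F^*A)\big),\qquad H^0(Y,N)=\ker C_A .$$
The functor $\Phi$ respects both descriptions, naturally in $Y$. This defines $\alpha$ and $\beta$. It remains to express the pairing through operations that $\Phi$ respects.

Represent $v\in H^0(X,B\otimes A)$ by local sections $f_a$ of $F^*A$, with $f_a-f_b=F^*c_{ab}$. The cocycle $(c_{ab})$ is the class of $v$ in $H^1(X,A)$. It defines an extension in $\mathrm{EF}(X)$,
$$0\to A\to E\to\mathcal O\to0,$$
with local lifts $e_a$ of $1$ satisfying $e_b-e_a=c_{ab}$.

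The sections $f_a+F^*e_a$ glue to a splitting $m:\mathcal O\to F^*E$ of the pulled-back extension. Every splitting has this form: two splittings differ by an element of $H^0(X,F^*A)=F^*H^0(X,A)$, which we may add to all the $f_a$ without changing $v$.

For $w\in\ker C_A\subset H^0(X,\omega\otimes F^*A)$, we have locally
$$C_{E\otimes A}(m\otimes w)=C(f_a\otimes w)+e_a\otimes C(w)=C(f_a\otimes w).$$
So $C_{E\otimes A}(m\otimes w)$ lies in the subspace $H^0(X,\omega\otimes A\otimes A)$. Its image under the multiplication $A\otimes A\to A$ is $\langle v,w\rangle$.

This recipe uses only the extension attached to $v$, an arbitrary splitting $m$, maps induced by morphisms in $\mathrm{EF}(X)$, and $C_{E\otimes A}$. Naturality of the maps $\gamma_E$ and (2) now give (3). ∎

## 5. Recovering the curve

For $y\in\widetilde X(k)=\varprojlim Y(k)$, let $y_Y$ be its image in $Y$, which we also view as a divisor on $\widetilde X$. Let $\Gamma_y(W)\subset\Gamma(W)$ be the space of sections vanishing at $y$. It is the increasing union of the spaces $\Gamma(W(-y_Y))$.

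By global generation, $\Gamma_y(B)$ and $\Gamma_y(N)$ have codimension $p-1$. Moreover, $\Gamma_y(B)$ determines $y$. Indeed, if $z\ne y$, choose $Y$ so large that $z_Y\neq y_Y$ and $B(-y_Y)$ is positive. Then some section of $B$ vanishes at $y$ and not at $z$.

**Proposition 5.1.** *There is a $\Pi$-equivariant bijection $u:\widetilde X(k)\to\widetilde X'(k)$ such that*
$$\alpha\,\Gamma_y(B)=\Gamma_{u(y)}(B'),\qquad \beta\,\Gamma_y(N)=\Gamma_{u(y)}(N').$$

*Proof.* Fix $y$. Apply Lemma 3.4 on $\widetilde X'$ to the subspaces $\alpha\Gamma_y(B)$ and $\beta\Gamma_y(N)$. We obtain finitely many $v_i\in\Gamma_y(B)$ and $w_j\in\Gamma_y(N)$ such that:

- the $\alpha v_i$ generate $B'(-Z')$, with $Z'$ effective and $p\deg Z'<2g-2$;
- the $\beta w_j$ span the generic fibre $N'_{K'}$.

Let $Y$ be any cover on which all the $v_i$ and $w_j$ are defined. Put
$$V_Y=\Gamma(B(-y_Y)),\qquad W_Y=\Gamma(N(-y_Y)).$$
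These spaces contain the $v_i$ and the $w_j$ respectively. Choose a nonconstant function $f\in\Gamma(\mathcal O(y_Y))$. For $v\in V_Y$ and $w\in W_Y$, the sections $fv$ and $fw$ are regular, and (3) gives
$$\langle\alpha(fv),\beta w\rangle=\gamma\big(f\langle v,w\rangle\big)=\langle\alpha v,\beta(fw)\rangle.\tag{4}$$

Suppose that $\sum c_l\,\alpha(x_l)=0$, with $c_l\in K'$ and $x_l\in V_Y$. By (4), the vector $\sum c_l\,\alpha(fx_l)$ pairs to zero with every $\beta w_j$, so it is zero. Hence there is a $K'$-linear endomorphism $T$ of $B'_{K'}$ with $T(\alpha v)=\alpha(fv)$ for all $v\in V_Y$.

The map $T$ sends the generators $\alpha v_i$ of $B'(-Z')$ to regular sections of $B'$. By Lemma 2.2, it is multiplication by some $t\in K'$. Using (4) again, we obtain
$$\alpha(fv)=t\,\alpha v,\qquad\beta(fw)=t\,\beta w\qquad(v\in V_Y,\ w\in W_Y).$$
The function $t$ is nonconstant, because $f$ is nonconstant and $\alpha$ is $k$-linear and injective. So $t$ has a pole. The left-hand sides are regular, so all elements of $\alpha V_Y$ and $\beta W_Y$ vanish at that pole.

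Thus the common zero set of $\alpha V_Y$ and $\beta W_Y$ in $\widetilde X'(k)$ is nonempty. It is a closed subset of the zero set of one nonzero section, which is a profinite set. These common zero sets decrease as $Y$ grows. By compactness, they have a common point $y'$.

It follows that $\alpha\Gamma_y(B)\subset\Gamma_{y'}(B')$ and $\beta\Gamma_y(N)\subset\Gamma_{y'}(N')$. Comparing codimensions gives equality.

The point $y'$ is unique, since $\Gamma_{y'}(B')$ determines it. Put $u(y)=y'$. Uniqueness gives equivariance. The same argument applied to $\alpha^{-1},\beta^{-1},\gamma^{-1}$ gives the inverse map. ∎

Call a subset of $\widetilde X(k)$ *thin* if it has finite image in $X(k)$. Equivalently, it lies in finitely many $\Pi$-orbits. The bijection $u$ and its inverse preserve thin sets. The zeros and poles of a nonzero rational function form a thin set.

**Proposition 5.2.** *There is a $\Pi$-equivariant $k$-isomorphism $\sigma:K\to K'$ such that, for each $f\in K$, we have $\sigma(f)(u(y))=f(y)$ for all $y$ outside a thin set.*

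*Proof.* Let $K_0$ be the set of $f\in K$ for which such a function $\sigma(f)\in K'$ exists. The function $\sigma(f)$ is then unique. So $K_0$ is a subfield, and $\sigma:K_0\to K'$ is an equivariant $k$-homomorphism.

Suppose that the polar divisor $Z$ of $f$ has degree small enough that $B(-Z)$ is positive. Choose a nonzero $v\in\Gamma(B(-Z))$. For $y$ outside $Z$, the section $fv-f(y)v$ vanishes at $y$. Therefore $\alpha(fv)-f(y)\,\alpha v$ vanishes at $u(y)$.

Choose a $K'$-linear form $\ell$ on $B'_{K'}$ with $\ell(\alpha v)=1$. Then $\ell(\alpha(fv))$ takes the value $f(y)$ at $u(y)$, for $y$ outside a thin set. So $f\in K_0$.

By Lemma 3.5, $K_0=K$. The symmetric construction gives an inverse to $\sigma$. ∎

Taking invariants under open normal subgroups of $\Pi$, we obtain an isomorphism $h:X'\to X$, together with compatible $\Pi$-equivariant isomorphisms $Y'\to Y$ above it.

## 6. Recovering the functor

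Use these isomorphisms to identify $X'$ with $X$ and each $Y'$ with $Y$. Now $\Phi$ is a tensor autoequivalence of $\mathrm{EF}(X)$ and $\sigma$ is the identity. We have identifications of algebras $\Phi(A_Y)=A_Y$, compatible with $\Pi$ and with the transition maps. We must show that $\Phi\cong\mathrm{id}$.

**Step 1: $\gamma$ acts on $\mathcal P$ by a scalar $c\in k^\times$.**

Suppose that $\sum f_iv_i=0$, with $f_i\in K$ and $v_i\in\Gamma(B)$. For $y$ outside a thin set, the section $\sum f_i(y)v_i$ vanishes at $y$. By Propositions 5.1 and 5.2, the rational section $\sum f_i\,\alpha(v_i)$ vanishes outside a thin set, so it is zero.

Thus $\alpha$ extends to a $K$-linear endomorphism of $B_K$. It preserves $\Gamma(B)$, which generates $B$, so it is a regular endomorphism of $B$. By Lemma 2.2, it is a constant scalar. The same holds for $\beta$, since $N\cong B$. The claim follows from (3).

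**Step 2: bundles trivialized by an étale cover.**

Let $M$ become trivial on $Y$. Choose an isomorphism of $A_Y$-modules $\theta:M\otimes A_Y\to A_Y^{\oplus r}$, and consider
$$\Phi(\theta)^{-1}\circ\theta:\ M\otimes A_Y\to\Phi M\otimes A_Y .$$
Two choices of $\theta$ differ by a matrix in $\mathrm{GL}_r(k)$, which $\Phi$ fixes. So this isomorphism is independent of $\theta$. It is therefore Galois-equivariant, and it descends to an isomorphism $\kappa_M:M\to\Phi M$, independent of $Y$.

Morphisms between trivial bundles on $Y$ are constant matrices. Hence $\kappa$ is natural in $M$. It is compatible with tensor products by construction, and therefore also with $F^*$.

Suppose that $\eta\in\Gamma(\omega\otimes M)$ has all its coordinates with respect to $\theta$ in $\mathcal P$. Naturality of $\gamma$ and Step 1 give
$$\gamma_M(\eta)=c\,\kappa_M(\eta).\tag{5}$$

**Step 3: descent along Frobenius.**

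Let $E\in\mathrm{EF}(X)$. Choose $n\ge1$ such that $M=F^{n*}E$ is trivialized by an étale cover, and put $q=p^n$. We claim that
$$\kappa_M:F^{n*}E\to F^{n*}\Phi E$$
equals $F^{n*}\lambda_E$ for an isomorphism $\lambda_E:E\to\Phi E$.

Put $W=N_n\otimes E$. There is an exact sequence
$$0\to W\to F^n_*(\omega\otimes M)\xrightarrow{\,C^n\,}\omega\otimes E\to0 .$$
The bundle $W$ is positive, by Lemma 3.1. Choose $L$ of positive degree, small enough that $W\otimes L^{-1}$ is positive and Lemma 3.6 applies. Choose sections $w_1,\dots,w_m$ generating $W\otimes L^{-1}$.

By the projection formula, each $w_j$ is an element of $\Gamma(\omega\otimes M\otimes L^{-q})$. Its coordinates with respect to $\theta$ lie in $\Gamma(\omega\otimes L^{-q})$. Multiplying $w_j$ by a section $s\in\Gamma(L)$ multiplies these coordinates by $s^q$.

By Lemma 3.6, we can choose $s\ne0$ such that the sections $\eta_j=sw_j\in\Gamma(W)$ have all their coordinates in $\mathcal P$. These sections span the generic fibre of $W$. By (2) and (5),
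$$C^n\big(c\,\kappa_M(\eta_j)\big)=C^n\big(\gamma_M(\eta_j)\big)=\gamma_E(C^n\eta_j)=0 .$$
Hence the surjection
$$C^n\circ F^n_*(1\otimes\kappa_M):\ F^n_*(\omega\otimes M)\to\omega\otimes\Phi E$$
vanishes on $W$ generically, and therefore everywhere. So it equals $(1\otimes\lambda_E)\circ C^n$ for a surjection $\lambda_E:E\to\Phi E$. The ranks are equal, so $\lambda_E$ is an isomorphism.

Finally, $(1\otimes\lambda_E)\circ C^n=C^n\circ F^n_*(1\otimes F^{n*}\lambda_E)$. A function $\varphi$ with $C^n(\varphi\eta)=0$ for all local forms $\eta$ is zero. Applying this to matrix entries gives $F^{n*}\lambda_E=\kappa_M$, as claimed.

**Step 4: conclusion.**

The functor $F^{n*}$ is faithful on vector bundles, and $\kappa$ is natural and compatible with $\otimes$ and $F^*$. So $\lambda_E$ is independent of $n$, natural in $E$, and compatible with $\otimes$. Thus $\lambda$ is a tensor isomorphism $\mathrm{id}\cong\Phi$. This proves existence in Theorem A.

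For uniqueness, suppose that $h_1^*\cong h_2^*$ on $\mathrm{EF}(X)$. Then $h_1^*$ and $h_2^*$ agree on torsion line bundles, which are dense in $\mathrm{Pic}^0(X)$. The automorphism group of a curve of genus at least 2 acts faithfully on its Jacobian. Hence $h_1=h_2$. This proves Theorem A. ∎

## 7. Consequences

*Proof of Corollary B.* Since $k$ is algebraically closed, the fibre functors at any two points of $X(k)$ are isomorphic. So the map is well defined. An isomorphism $\pi^N(X',x')\to\pi^N(X,x)$ induces a tensor equivalence $\mathrm{EF}(X)\to\mathrm{EF}(X')$. By Tannakian duality, two isomorphisms induce isomorphic tensor functors exactly when they are conjugate under $\pi^N(X,x)(k)$. Now apply Theorem A. ∎

**Corollary C.** *Let $X,X'$ be smooth projective geometrically connected curves of genus at least 2 over a perfect field $k_0$ of characteristic $p$, with rational points $x,x'$. If $\pi^N(X,x)\cong\pi^N(X',x')$ as $k_0$-group schemes, then $X\cong X'$ over $k_0$.*

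*Proof.* Nori's group commutes with separable algebraic base change [No]. Corollary B gives an isomorphism of the curves over $\overline{k_0}$. By uniqueness it is Galois-invariant, so it descends. ∎

Now let $X$ be a curve of any genus over $k$, and let $S\subset X(k)$ be a finite set with $2g-2+|S|>0$. Consider the Galois covers $Y\to X$ which are étale outside $S$ and tamely ramified over $S$. Let $\mathrm{EF}(X,S)$ be the direct limit, over these covers, of the categories of $\mathrm{Gal}(Y/X)$-equivariant essentially finite bundles on $Y$. This is the tame parabolic version of $\mathrm{EF}(X)$.

**Corollary D.** *Let $(X,S)$ and $(X',S')$ be two such pointed curves. If $\mathrm{EF}(X,S)$ and $\mathrm{EF}(X',S')$ are tensor equivalent, there is a $k$-isomorphism $X'\to X$ taking $S'$ onto $S$.*

*Proof.* As in §4, the étale algebras in $\mathrm{EF}(X,S)$ correspond to the tame covers. The modules over the algebra of $Y$ form $\mathrm{EF}(Y,S_Y)$, where $S_Y$ is the preimage of $S$. We therefore get a correspondence $Y\mapsto Y'$ preserving Galois groups, and Galois-equivariant equivalences $\mathrm{EF}(Y,S_Y)\cong\mathrm{EF}(Y',S_{Y'})$.

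Tame inertia acts semisimply on the fibres of an equivariant bundle, and the bundle descends exactly when these actions are trivial. So $\mathrm{Ext}^1(\mathcal O,\mathcal O)$ in $\mathrm{EF}(Y,S_Y)$ is $H^1(Y,\mathcal O)$. Hence $Y$ and $Y'$ have the same genus. By Riemann–Hurwitz, a map of covers $Y_1\to Y$ is unramified if and only if $Y_1'\to Y'$ is.

An object of $\mathrm{EF}(Y,S_Y)$ lies in $\mathrm{EF}(Y)$ exactly when one of its Frobenius pull-backs becomes trivial on an unramified cover of $Y$. So our equivalence restricts to $\mathrm{EF}(Y)\cong\mathrm{EF}(Y')$.

By hyperbolicity and the known structure of the prime-to-$p$ fundamental group [SGA1, XIII, 2.12], we can choose $Y$ of genus at least 2 such that $Y\to X$ is branched at every point of $S$ and $Y'\to X'$ at every point of $S'$. Theorem A gives an isomorphism $Y'\to Y$, which is Galois-equivariant by uniqueness. It induces an isomorphism $X'\to X$ matching the branch loci. ∎
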